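\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Kvar}[1]{\operatorname{K}_0(\mathit{Var}_{#1})}
\newcommand{\Kdm}{\operatorname{K}_0(\mathit{DM}_{\C})}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\st}{/\!\!/}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
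\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}
\title[Motivic zeta functions of tori]{Algebraic tori with irrational motivic zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the motivic zeta function of an algebraic torus need not be
rational, even after inverting the class of the affine line. This follows from
a criterion for twisted forms of varieties with a finite group action, which we
prove by measuring symmetric powers with Morava $E$--theory. The criterion also
shows that rationality of the zeta function of a threefold does not descend
along quadratic extensions.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a quasi-projective variety over a field $k$ of characteristic zero.
Its \emph{motivic zeta function}, introduced by Kapranov in \cite{Kapranov}, is
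the series
$$\zeta_X(t)=\sum_{n\ge 0}[\Sym^n X]\,t^n$$
with coefficients in the Grothendieck ring of varieties $\Kvar{k}$. We write
$\LL$ for the class of the affine line. A power series over a ring is called
\emph{rational} if its product with some polynomial with constant term $1$ is a
polynomial. Kapranov proves that $\zeta_X$ is rational for a curve with a
rational point, and Litt in \cite{Litt} removes the assumption on the point.

Larsen and Lunts show in \cite{LL1} and \cite{LL2} that $\zeta_X$ is irrational
for complex surfaces of nonnegative Kodaira dimension, and Shein in
\cite{Shein} extends this to higher dimensions. Ershov in \cite{Ershov} finds
complex Fano varieties with irrational zeta function. These arguments take place
modulo $\LL$, so they say nothing about the localization
$\Kvar{k}[\LL^{-1}]$, over which Denef and Loeser in \cite{DenefLoeser} had
conjectured rationality. In \cite{LL3}, Larsen and Lunts disprove this
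conjecture by means of a K3 surface over $\Q$. Shein asks in the introduction of
\cite{Shein} when $\zeta_X$ is rational over the localization.

The zeta function of each of these varieties is irrational already in
$\Kvar{\C}[[t]]$. For forms of very simple varieties, the results known to us go
in the other direction. Larsen and Lunts prove in \cite{LL2} that complex linear
algebraic groups have rational zeta functions. Over an arbitrary $k$, rationality
modulo $\LL$ holds for Severi--Brauer varieties by Koll\'ar \cite{Kollar} and
Shein \cite{Shein}, and for geometrically rational surfaces by Porzio
\cite{Porzio}. This leaves the question whether linear algebraic groups have
rational zeta functions over non-closed fields. To our knowledge it has been
open even for tori, where it is trivial in the split case.

\medskip

We answer it in the negative.

\begin{thm}[Theorem \ref{tori}]
There is a torus $T$ over $k=\Q(s_1,s_2,s_3)$, split by
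$k(\sqrt{s_1},\sqrt{s_2},\sqrt{s_3})$, such that no finitely generated subring
of $\Kvar{k}[\LL^{-1}]$ contains all the classes $[\Sym^nT]$. In particular,
$\zeta_T$ is rational neither over $\Kvar{k}$ nor over $\Kvar{k}[\LL^{-1}]$.
There is also a form over $k$ of a smooth projective toric variety, with a
rational point, which has these properties.
\end{thm}

The theorem comes from a general criterion. Let $p$ be a prime and
$K=\C(s_1,\dots,s_r)$, where $r\ge0$. The group $G=(\mu_p)^r$ is the Galois
group of the extension of $K$ by the $p$-th roots of the $s_i$. Hence a complex
variety $X$ with an action of $G$ has a twisted form $\widetilde X$ over $K$.

\begin{thm}[Theorem \ref{criterion}]
Let $G$ act faithfully on a connected smooth projective complex variety $X$, and
let $Y$ be a smooth projective model of $X/G$. Suppose that $H^3(Y,\Z)$ contains
an element of order $p$, and that $H^2(X,\cO_X)=0$ or $r=0$. Then no finitely
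generated subring of $\Kvar{K}/(\LL-1)$ contains all the classes
$[\Sym^n\widetilde X]$. In particular, $\zeta_{\widetilde X}$ is not rational
over $\Kvar{K}[\LL^{-1}]$.
\end{thm}

For tori we combine this with Saltman's multiplicative invariant fields with
nontrivial Brauer group. In Proposition \ref{threefold} we also obtain a
threefold over $\C(s)$ whose zeta function is irrational, but becomes rational
over $\C(\sqrt s)$.

The idea is that the order of the torsion in the cohomology of smooth projective
varieties stays bounded in a finitely generated subring, whereas symmetric powers
create torsion of unbounded order. In Section \ref{twisted}, the motivic Serre
invariant takes us from $K$ to $\C$ and makes the quotient $X/G$ appear. To deal
with the singularities of symmetric powers, we construct in Section
\ref{measure} a measure on stacks from Morava $E$--theory of height $h$. In
Section \ref{torsion} we find torsion of large order, letting $h$ grow with the
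symmetric power.

Section \ref{measure} follows the strategy of Bergh, Gorchinskiy, Larsen and
Lunts in \cite{BGLL}, who extend the categorical measure to stacks and derive a
product formula for symmetric powers. Product formulas for Euler characteristics
in Morava $K$--theory are due to Tamanoi, \cite{Tamanoi}. Torsion in cohomology
was used as a measure by Ekedahl in \cite{Ekedahl}, and Ershov in \cite{Ershov}
uses divided powers of unramified classes to distinguish symmetric powers modulo
$\LL$.

\section{Power structures}
\label{power}
We begin with some formal properties of the zeta function. Varieties are
quasi-projective and reduced, but possibly disconnected. The map
$X\mapsto\zeta_X$ extends to a group homomorphism
$$\Kvar{k}\longrightarrow 1+t\Kvar{k}[[t]],\quad x\mapsto\zeta_x.$$

Let $U$ be a complex variety and let $I_1,I_2,\dots$ be finite sets. Define
integers $b_l$ by
\begin{equation}\label{exponents}
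1+\sum_{i\ge1}|I_i|\,t^i=\prod_{l\ge1}(1-t^l)^{-b_l}.
\end{equation}
For a finitely supported sequence $j=(j_1,j_2,\dots)$ of nonnegative integers,
let $C_j(U)$ be the variety of $(\sum j_i)$-tuples of distinct points of $U$. The
group $S_j=\prod_i S_{j_i}$ acts freely on it. Gusein-Zade, Luengo and
Melle-Hern\'andez show in \cite{GLM} that
\begin{equation}\label{glm}
\sum_j\Big[\Big(C_j(U)\times\prod_iI_i^{j_i}\Big)\Big/S_j\Big]\,t^{\sum ij_i}
=\prod_{l\ge1}\zeta_U(t^l)^{b_l}.
\end{equation}
In their terms, both sides are the $[U]$-th power of the series
\eqref{exponents}.

Fix a prime $p$ and put $R=\Kvar{\C}/(\LL-1)$. For $N\ge0$, let $R_N\subseteq R$
be the subgroup generated by the classes of those smooth projective varieties $W$
for which $p^N$ kills the torsion of $H^*(W,\Z_p)$. By the K\"unneth formula,
$R_N$ is a subring. By resolution of singularities, $R$ is the increasing union
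of the $R_N$. We call a series in $1+tR[[t]]$ \emph{bounded} if all its
coefficients lie in one $R_N$. Bounded series form a group which is stable under
the substitutions $t\mapsto t^l$.

\begin{rem}\label{fg}
The coefficients of a rational series lie in the subring generated by the
coefficients of its numerator and denominator. A series in $1+tR[[t]]$ with
coefficients in a finitely generated subring is bounded. Moreover, the projection
$\Kvar{k}\to\Kvar{k}/(\LL-1)$ factors through $\Kvar{k}[\LL^{-1}]$. So all our
claims will follow once suitable series are shown to be unbounded.
\end{rem}

\begin{rem}\label{generators}
For a finite group $\Gamma$, two additive invariants of complex
$\Gamma$-varieties coincide if they coincide on smooth projective
$\Gamma$-varieties. This follows by induction on the dimension from equivariant
compactification and resolution.
\end{rem}

\section{Twisted forms}
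\label{twisted}
Let $K=\C(s_1,\dots,s_r)$, let $L=K(s_1^{1/p},\dots,s_r^{1/p})$, and let
$G=(\mu_p)^r$ be the Galois group of $L$ over $K$. For a complex $G$-variety $X$,
we put
$$\widetilde X=(X\times_\C\Spec L)/G.$$

The following lemma rests on Edixhoven's construction of N\'eron models in
\cite{Edixhoven}. For its relation with Serre invariants, compare Hartmann,
\cite{Hartmann}.

\begin{lem}\label{serre}
There is a ring homomorphism $S:\Kvar{K}/(\LL-1)\to R$ such that
$S([\widetilde X])=[X^G]$ for all complex $G$-varieties $X$.
\end{lem}

\begin{proof}
Let $\kappa$ be a field containing $\C$. By Theorem 5.4 of Nicaise,
\cite{Nicaise}, there is a ring homomorphism
$$\Kvar{\kappa((s))}\longrightarrow\Kvar{\kappa}/(\LL-1)$$
which sends a smooth proper variety to the class of the special fiber of any weak
N\'eron model. It sends $\LL=[\PP^1]-1$ to $1$.

Let $Z$ be a smooth projective $\kappa$-variety with an action of $\mu_p$. Put
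$\Lambda=\kappa[[s]]$ and $\Lambda'=\kappa[[s^{1/p}]]$, and consider
$$\cN=\big(\Res_{\Lambda'/\Lambda}(Z\times_\kappa\Lambda')\big)^{\mu_p}.$$
This is the fixed locus of a group of invertible order on a smooth
$\Lambda$-scheme, so it is smooth. Its generic fiber is the twist of $Z$ by
$\kappa((s^{1/p}))$. As $Z$ is proper, every point of the generic fiber over an
unramified extension extends to $\cN$. Thus $\cN$ is a weak N\'eron model. Its
special fiber is the scheme of invariant $(p-1)$-jets of $Z$. Truncation of jets
exhibits it as a tower of torsors under vector bundles over $Z^{\mu_p}$, namely
under eigenbundles of the tangent bundle of $Z$. Hence the twist of $Z$ is sent
to $[Z^{\mu_p}]$.

Now define $S$ as the base change to $\C((s_1))\dotsm((s_r))$, followed by these
homomorphisms for $s_r,\dots,s_1$. Each step replaces a smooth projective
$G$-variety by the fixed locus of one factor of $G$, twisted by the remaining
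factors. This proves the formula for smooth projective $X$, and Remark
\ref{generators} gives the general case.
\end{proof}

Twisting commutes with symmetric powers. Therefore $S$ maps
$\zeta_{\widetilde X}$ to
$$A_X(t):=\sum_{n\ge0}[(\Sym^nX)^G]\,t^n\in1+tR[[t]].$$
For a subgroup $H\subseteq G$, let $X_H$ be the locus of points with stabilizer
exactly $H$, and put $x_H=[X_H/G]$. An invariant effective zero-cycle is uniquely
a sum of orbits, and an orbit in $X_H$ has degree $[G:H]$. This gives a morphism,
bijective on complex points, from a disjoint union of products of symmetric
powers of the $X_H/G$ onto $(\Sym^nX)^G$. Hence
\begin{equation}\label{orbits}
A_X(t)=\prod_{H\subseteq G}\zeta_{x_H}\big(t^{[G:H]}\big).
\end{equation}

\section{A measure on the Grothendieck ring of stacks}
\label{measure}
From now on we work over $\C$, until we return to twisted forms in Section
\ref{unbounded}. We write $W\st\Gamma$ for the quotient stack of a variety $W$ by
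a finite group $\Gamma$, and $W/\Gamma$ for the quotient variety. Cohomology of a
stack means cohomology of its homotopy type, which for $W\st\Gamma$ is the Borel
construction.

\subsection{Morava theories}
\label{morava}
Fix $h\ge1$, and let $E$ be the completed Johnson--Wilson spectrum of height $h$
at $p$. It is a complex orientable $E_\infty$-ring spectrum (see Baker and
Richter, \cite{BakerRichter}). Its coefficient ring $E_*$ is the completion of
$\Z_{(p)}[v_1,\dots,v_h,v_h^{-1}]$ at $(p,v_1,\dots,v_{h-1})$, where $v_i$ has
degree $2p^i-2$. For a space $B$, let $E^B$ be the $E$-module of cochains on $B$.
An $E$-module is perfect if and only if its homotopy is finitely generated,
because $E_*$ is noetherian of finite global dimension.

Let $F$ be the perfect $E$-module $E/(v_1,\dots,v_{h-1})$. Then
$F_*=\Z_p[v_h^{\pm1}]$, and $F/p$ is Morava $K$--theory $K(h)$. We need the
following facts.

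\begin{enumerate}
\item[(a)] For every finite group $\Gamma$, the $E_*$-module $E^*(B\Gamma)$ is
finitely generated (Ravenel \cite{Ravenel}, and Section 8 of Hovey and Strickland
\cite{HoveyStrickland}).
\item[(b)] If $\Gamma$ is cyclic and its Sylow $p$-subgroup has order $p^a$, then
$E^*(B\Gamma)$ is free on $1,x,\dots,x^{p^{ah}-1}$, where $x$ is the Euler class
of a faithful character. If $\Gamma$ is a symmetric group, then $E^*(B\Gamma)$ is
free on generators of even degree (Hopkins, Kuhn and Ravenel \cite{HKR},
Strickland \cite{Strickland}).
\item[(c)] For every finite group $\Gamma$, the norm map
$K(h)_*(B\Gamma)\to K(h)^{-*}(B\Gamma)$ is an isomorphism (Greenlees and Sadofsky
\cite{GreenleesSadofsky}). It sends the class of a point to the transfer of $1$
from the trivial subgroup. In particular, this transfer is nonzero.
\item[(d)] For finite complexes $W$ of dimension less than $2p^h-2$, and for
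$0\le i<2p^h-2$, there are natural isomorphisms $F^i(W)\cong H^i(W,\Z_p)$ and
$(F/p^e)^i(W)\cong H^i(W,\Z/p^e)$. Indeed, the Atiyah--Hirzebruch spectral
sequence has no room for differentials, and has at most one nonzero term in each
total degree.
\end{enumerate}

\subsection{The measure}
Let $R_E$ be the abelian group generated by the equivalence classes of perfect
$E$-modules, with the relations $[M\oplus M']=[M]+[M']$ and $[\Sigma^2M]=[M]$.
The tensor product over $E$ makes it a commutative ring. We do not impose
relations for non-split cofiber sequences, so that torsion remains visible. For
$N\ge0$, the formula
$$\tau_N(M)=\sum_{0\le i<2p^h-2}
\length_{\Z_p}\big(p^N\Tors\pi_i(F\otimes_EM)\big)$$
defines a group homomorphism $\tau_N:R_E\to\Z$. Here we use that the
$\pi_i(F\otimes_EM)$ are finitely generated over $\Z_p$ and periodic in $i$ with
period $2p^h-2$.

Let $\Kdm$ be the Grothendieck ring of Deligne--Mumford stacks of finite type
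over $\C$, defined by the scissors relations. Generalizing a theorem of Bittner
\cite{Bittner}, Bergh proves in Theorem 1.1 of \cite{Bergh} that it has the
following presentation. The generators are the smooth proper stacks. The
relations are $[\emptyset]=0$ and
\begin{equation}\label{blowup}
[\cY]-[\cD]=[\cX]-[\cZ],
\end{equation}
where $\cY\to\cX$ is the blow-up along a smooth center $\cZ$, or a root stack
along a smooth divisor $\cZ$, and $\cD\subset\cY$ is the exceptional divisor.
(Bergh states the relation for a blow-up followed by a root, which is
equivalent.)

\begin{prop}\label{nu}
There is a ring homomorphism $\nu:\Kdm\to R_E$ with $\nu(\cX)=[E^{\cX}]$ for
smooth proper $\cX$. It satisfies $\nu(\LL)=1$.
\end{prop}

\begin{proof}
Stratify $\cX$ by smooth substacks which are gerbes over varieties. Each
connected stratum fibers over a finite complex with fiber some $B\Gamma$. By (a)
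and the Gysin sequences, $E^{\cX}$ is perfect. Consequently
$E^{\cX\times\cX'}\simeq E^{\cX}\otimes_EE^{\cX'}$.

It remains to check \eqref{blowup}. We may assume that $\cZ$ is connected. If it
has codimension zero, the relation is additivity for disjoint unions, so we assume
that the codimension is positive. The real oriented blow-ups of $\cX$ along $\cZ$
and of $\cY$ along $\cD$ coincide. Hence $\cX$ is the homotopy pushout of
$\cZ\leftarrow\cD\rightarrow\cY$. So the maps $E^{\cX}\to E^{\cY}$ and
$E^{\cZ}\to E^{\cD}$ have the same cofiber $Q$.

Let $i:\cD\to\cY$ be the inclusion, let $g:\cD\to\cZ$ be the projection, and let
$x\in E^2(\cD)$ be the Euler class of the normal bundle of $\cD$. The fiber of $g$
is a projective space or the classifying space of a cyclic group. In both cases
its cohomology is free on $1,x,\dots,x^{\rho-1}$ for some $\rho$. By the
Leray--Hirsch argument, the maps $z\mapsto x^jg^*z$ give equivalences
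$$E^{\cD}\simeq\bigoplus_{j=0}^{\rho-1}\Sigma^{-2j}E^{\cZ},\qquad
Q\simeq\bigoplus_{j=1}^{\rho-1}\Sigma^{-2j}E^{\cZ}.$$
Since $i^*i_!$ is multiplication by $x$, the maps $z\mapsto i_!(x^{j-1}g^*z)$ for
$1\le j<\rho$ define a section of $E^{\cY}\to Q$. Thus
$E^{\cY}\simeq E^{\cX}\oplus Q$ and $E^{\cD}\simeq E^{\cZ}\oplus Q$, which gives
the relation. Finally, $\nu(\PP^1)=2$.
\end{proof}

In particular, $\nu$ induces a ring homomorphism $R\to R_E$. For smooth proper
$\cX$ we have $F\otimes_EE^{\cX}\simeq F^{\cX}$. So $\tau_N\nu(\cX)\ge0$, with
equality if and only if $p^N$ kills the torsion of $F^*(\cX)$.

\subsection{Symmetric powers}
For a variety $Z$ with an action of a finite group $G$, we put
$$\cS^m(Z\st G)=Z^m\st(G\wr S_m),\qquad
\Phi_{Z\st G}(t)=\sum_{m\ge0}\nu\big(\cS^m(Z\st G)\big)\,t^m.$$
These stacks are smooth and proper if $Z$ is smooth and projective. We want to
express $\Phi_{Z\st G}$ by zeta functions of varieties. The next lemma replaces
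stabilizers by finite sets.

\begin{lem}\label{wreath}
Let $\Lambda_1,\dots,\Lambda_l$ be finite groups such that $E^*(B\Lambda_i)$ has a
basis of even degree, indexed by a set $I_i$. Let $S_j=\prod_{i\le l}S_{j_i}$ act
on a variety $W$, and let $\prod_i\Lambda_i\wr S_{j_i}$ act on $W$ through $S_j$.
Then
$$\nu\Big(W\st\prod_i\Lambda_i\wr S_{j_i}\Big)
=\nu\Big(\Big(W\times\prod_iI_i^{j_i}\Big)\st S_j\Big).$$
\end{lem}

\begin{proof}
Both sides are additive in $W$, so by Remark \ref{generators} we may assume that
$W$ is smooth and projective. By the K\"unneth equivalence, the left hand side is
the class of the homotopy fixed points
$$\Big(E^W\otimes_E\bigotimes_i(E^{B\Lambda_i})^{\otimes j_i}\Big)^{hS_j}.$$
Write $E^{B\Lambda_i}$ as a sum of even suspensions of $E$, indexed by $I_i$, and
expand the tensor powers. As a module with $S_j$-action, the result is a sum over
the orbits of $S_j$ on $\prod I_i^{j_i}$. The summand of an orbit is induced from
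its stabilizer $\Gamma$, which is a product of symmetric groups $S_a$. The
inducing module is a tensor product of modules $(\Sigma^{2d}E)^{\otimes a}$.

Now $(\Sigma^{2d}E)^{\otimes a}$ is the suspension of $E$ by $d$ times the complex
permutation representation of $S_a$. A Thom class identifies it with
$\Sigma^{2da}E$ with trivial action. Hence the orbit contributes an even
suspension of $E^{W\st\Gamma}$. Summing over the orbits gives the right hand side.
\end{proof}

Choose sets $I_i$ indexing homogeneous bases of $E^*(BS_i)$, and define $b_l$ by
\eqref{exponents}. For a series $B$ with constant term $1$, put
$$\Psi(B)=\prod_{l\ge1}B(t^l)^{b_l}.$$

\begin{prop}\label{product}
Let an elementary abelian $p$-group $G$ act on a variety $Z$. Then
$$\Phi_{Z\st G}=\Psi(\nu(\zeta_y)),\quad\text{where }
y=\sum_{H\subseteq G}|H|^h\,[Z_H/G].$$
\end{prop}

\begin{proof}
Both sides are multiplicative with respect to decompositions of $Z$ into a closed
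$G$-subvariety and its complement. So we may assume $Z=Z_H$. Write $G=H\times G'$.
Then $G'$ acts freely, and $\cS^m(Z\st G)=U^m\st(H\wr S_m)$ for $U=Z/G'$. By (b),
$E^*(BH)$ has an even basis indexed by a set $I$ with $|H|^h$ elements. Lemma
\ref{wreath} gives
$$\nu(\cS^m(Z\st G))=\nu\big((U\times I)^m\st S_m\big).$$
This reduces us to the case where $G$ is trivial.

In this case, stratify $Z^m\st S_m$ according to the coincidences among the
coordinates. The stratum with $j_i$ points of multiplicity $i$ is
$C_j(Z)\st\prod_iS_i\wr S_{j_i}$. By Lemma \ref{wreath}, it has the same measure
as the variety $(C_j(Z)\times\prod_iI_i^{j_i})/S_j$. Now apply \eqref{glm}.
\end{proof}

\section{Torsion}
\label{torsion}
In this section we make the following assumption.

\begin{enumerate}
\item[$(*)$] The group $G=(\mu_p)^r$ acts faithfully on a connected smooth
projective complex variety $X$. A smooth projective model $Y$ of $X/G$ has an
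element of order $p$ in $H^3(Y,\Z)$. Either $H^2(X,\cO_X)=0$ or $r=0$.
\end{enumerate}

The torsion of $H^3(Y,\Z)$ is a birational invariant, and it is isomorphic to the
torsion of $H_2(Y,\Z)$. Our goal is the following statement.

\begin{prop}\label{growth}
Assume $(*)$. Let $N\ge0$ and $m=p^N$, and suppose that $2p^h-2>2m\dim X$. Then
$\tau_N\nu(\cS^m(X\st G))>0$.
\end{prop}

Choose an equivariant birational morphism $\pi:X'\to X$, with $X'$ smooth and
projective, such that the quotient map extends to an invariant morphism
$q:X'\to Y$. Let $U\subseteq X$ be the largest open set over which $\pi$ is an
isomorphism, and view it also as a subset of $X'$. For $r=0$ we take $X'=Y=X$. The
complement of $U$ in $X$ has codimension at least two. Hence
$H_2(U\st G,\Z)=H_2(X\st G,\Z)$.

\begin{lem}\label{lift}
The map $q_*:\Tors H_2(U\st G,\Z)\to\Tors H_2(Y,\Z)$ is surjective.
\end{lem}

\begin{proof}
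We may assume $H^2(X,\cO_X)=0$. Let
$$\varphi\in H^2(Y,\Q/\Z)=\Hom(H_2(Y,\Z),\Q/\Z)$$
vanish on the image of the map in question. We have to show that $\varphi$
vanishes on all torsion classes.

The class $q^*\varphi\in H^2(U\st G,\Q/\Z)=H^2(X\st G,\Q/\Z)$ vanishes on torsion.
So it lifts to $H^2(X\st G,\Q)=H^2(X,\Q)^G$. By the Lefschetz theorem on
$(1,1)$-classes, the lift is a rational combination of divisor classes. Hence it
vanishes on a dense invariant open set $V\subseteq U$. After shrinking $V$, the
action on $V$ is free and $V/G$ is open in $Y$. Then $\varphi$ vanishes on $V/G$.
By purity, $\varphi$ is a combination of divisor classes with coefficients in
$\Q/\Z$. Such classes lift to $H^2(Y,\Q)$ and vanish on torsion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
Choose a generator $\alpha$ of a direct summand $\Z/p^s$ of $H_2(Y,\Z)$, with
$s\ge1$, and a class $\varphi\in H^2(Y,\Z/p^s)$ with $\varphi(\alpha)=1$. By Lemma
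\ref{lift}, there are a closed connected oriented surface $C$ and a continuous map
$f:C\to U\st G$ such that $f_*[C]$ is torsion and $q_*f_*[C]=\alpha$. Let
$\kappa:C\to S^2$ be a map of degree one. Put $e=s+N$, and write $\cS$ for
$\cS^m(X\st G)$. We will construct a class in $(F/p^e)^{2m}(\cS)$ and evaluate it
on an extended power of a sphere.

\smallskip
\emph{The class.} Represent $\varphi$ by a map to the topological abelian group
$K(\Z/p^s,2)$. Adding up $m$ values gives a class
$\varphi^{(m)}\in H^2(\Sym^mY,\Z/p^s)$. Recall the Pontryagin powers of Thomas,
\cite{Thomas}. They are natural operations
$$H^{2i}(-,\Z/p^a)\longrightarrow H^{2pi}(-,\Z/p^{a+1})$$
which send the reduction of an integral class to the reduction of its $p$-th
power. Applying them $N$ times to $\varphi^{(m)}$ gives
$\psi\in H^{2m}(\Sym^mY,\Z/p^e)$.

The class $(qf)^*\varphi$ is the pullback under $\kappa$ of the reduction of the
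generator of $H^2(S^2,\Z)$. So on $\Sym^mC$, the class $\varphi^{(m)}$ becomes the
pullback of the hyperplane class of $\Sym^mS^2=\PP^m$, reduced modulo $p^s$. Hence
$\psi$ becomes the pullback of the generator under
\begin{equation}\label{collapse}
\Sym^mC\longrightarrow\Sym^mS^2\longrightarrow(S^2)^{\wedge m}/S_m=S^{2m},
\end{equation}
reduced modulo $p^e$.

By (d), we can view $\psi$ as an element of $(F/p^e)^{2m}(\Sym^mY)$, and this
description of its pullback to $\Sym^mC$ remains valid. Pull $\psi$ back to
$\cS^m(X'\st G)$, and push it forward by the Gysin map of the proper equivariant
morphism $\pi^m:X'^m\to X^m$. We obtain
$$\Theta\in(F/p^e)^{2m}(\cS).$$
Gysin maps commute with restriction to open subsets of the target. Therefore the
restriction of $\Theta$ to $\cS^m(U\st G)$ is the pullback of $\psi$.

\smallskip
\emph{Its value on a sphere.} For a spectrum $B$, let
$D_mB=(B^{\wedge m})_{hS_m}$ be its extended power. Thus $D_m$ sends the
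suspension spectrum of $(X\st G)_+$ to that of $\cS_+$. The top cell of $C$ splits
off stably, so there is a stable map $\sigma:S^2\to C_+$ with
$\kappa\sigma\simeq\mathrm{id}$. Let
$$a=f\sigma:S^2\longrightarrow(X\st G)_+.$$
Let $\theta\in F^{2m}(D_mS^2)$ be the pullback of the generator under
$D_mS^2\to(S^2)^{\wedge m}/S_m=S^{2m}$. By \eqref{collapse}, the pullback of
$\Theta$ to $D_m(C_+)$ is the reduction of $D_m(\kappa)^*\theta$. Hence
\begin{equation}\label{value}
D_m(a)^*\Theta=\theta\bmod p^e.
\end{equation}

Let $V=\C^m$ be the permutation representation of $S_m$. Then $D_mS^2$ is the Thom
space of $V$ over $BS_m$. By (b), $F^*(D_mS^2)$ is torsion free. We claim that
$\theta$ is not divisible by $p$. The quotient map $S^V\to S^V/S_m=S^{2m}$ may be
followed by the collapse onto a small disc in the image of the free locus. The
composite factors through the Pontryagin--Thom collapse of $S^V$ onto a
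neighborhood of a free orbit. So, under the Thom isomorphism, $\theta$ corresponds
to the transfer of $1$ from the trivial subgroup. By (c), its image in
$K(h)^0(BS_m)$ is nonzero, which proves the claim.

\smallskip
\emph{Integral classes.} Next we show that $D_m(a)^*$ vanishes on $F^*(\cS)$. Since
$f_*[C]$ is torsion, $a$ is rationally trivial. So $a\circ d\simeq0$ for a self-map
$d$ of $S^2$ of some positive degree, which we also call $d$. It follows that
$D_m(a)\circ D_m(d)\simeq0$.

The map $D_m(d)$ is induced by an equivariant self-map $\delta$ of $S^V$. Its
degree on the fixed sphere of a subgroup of $S_m$ is a power of $d$, hence
nonzero. By Segal's theorem (see \cite{tomDieck}), these degrees identify the ring
of equivariant stable self-maps of $S^V$ with the Burnside ring of $S_m$, a subring
of finite index in a product of copies of $\Z$. Hence $\delta\delta'$ is a nonzero
integer for some $\delta'$. This integer kills $D_m(a)$. As $F^*(D_mS^2)$ is
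torsion free, $D_m(a)^*$ vanishes on $F^*(\cS)$.

\smallskip
\emph{Conclusion.} Suppose that $p^N$ kills the torsion of $F^*(\cS)$. Then it
kills the Bockstein of $\Theta$, so $p^N\Theta$ is the reduction of a class in
$F^{2m}(\cS)$. Hence $D_m(a)^*(p^N\Theta)=0$. By \eqref{value}, $p^N\theta$ is
divisible by $p^e$. So $\theta$ is divisible by $p^{e-N}=p^s$, a contradiction.
\end{proof}

\section{Unbounded zeta functions}
\label{unbounded}
We can now prove the criterion. The notation $K$, $\widetilde X$ and $A_X$ is that
of Section \ref{twisted}.

\begin{thm}\label{criterion}
Assume $(*)$. Then the series $A_X$ is not bounded. Hence no finitely generated
subring of $\Kvar{K}/(\LL-1)$ contains all the classes $[\Sym^n\widetilde X]$, and
$\zeta_{\widetilde X}$ is rational neither over $\Kvar{K}$ nor over
$\Kvar{K}[\LL^{-1}]$.
\end{thm}

The difficulty is that the factors of \eqref{orbits} might cancel each other. We
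exclude this by passing from $A_X$ to a series whose coefficients are classes of
smooth proper stacks, on which $\tau_N\nu$ is nonnegative.

\begin{proof}
By Lemma \ref{serre} and Remark \ref{fg}, it suffices to prove the first
assertion. Suppose that all coefficients of $A_X=\sum a_it^i$ lie in $R_N$. Put
$m=p^N$ and $n=m|G|$. Write $a_1,\dots,a_n$ as integral combinations of classes of
smooth projective varieties whose torsion in $\Z_p$-cohomology is killed by $p^N$.
Let $d$ be a bound for the dimensions of these varieties and of $X$. Only now do we
choose the height $h$, subject to
$$2p^h-2>2nd.$$

A product of at most $n$ of the $a_1,\dots,a_n$ is an integral combination of
classes of smooth projective varieties $W$ of dimension at most $nd$, such that
$p^N$ kills the torsion of $H^*(W,\Z_p)$. By (d), $\tau_N\nu(W)=0$ for these $W$.
Therefore:
\begin{equation}\label{vanishing}
\text{$\tau_N\nu$ kills the coefficient of $t^n$ in }
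\prod_{l\ge1}A_X(t^l)^{e_l},\text{ for any integers }e_l.
\end{equation}

For $H\subseteq G$, the fixed locus $X^H$ is smooth and projective. Put
$\cX_H=X^H\st(G/H)$. By Proposition \ref{product},
\begin{equation}\label{phi}
\Phi_{\cX_H}=\Psi(\nu(\zeta_{y_H})),\quad\text{where }
y_H=\sum_{H'\supseteq H}[H':H]^h\,x_{H'}.
\end{equation}
These linear relations are unitriangular. So there are integers $\mu(H,H')$ with
$\mu(H,H)=1$ and $x_H=\sum_{H'\supseteq H}\mu(H,H')\,y_{H'}$.

For a series $B(t)$ with constant term $1$ and $c=\sum c_iw^i\in\Z[[w]]$, write
$B^c=\prod_iB(t^{p^i})^{c_i}$. Then $(B^c)^{c'}=B^{cc'}$, and \eqref{orbits}
becomes
$$A_X=\prod_{H'\subseteq G}\Big(\zeta_{y_{H'}}\big(t^{[G:H']}\big)\Big)^{P_{H'}},
\quad\text{where }P_{H'}=\sum_{H\subseteq H'}\mu(H,H')\,w^{\log_p[H':H]}.$$
Each polynomial $P_{H'}$ has constant term $1$. Let $M$ be an integer which, for
every $H'$, is at least the sum of the absolute values of the coefficients of
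$P_{H'}$. Put $c=(1-Mw)^{-1}$. Then each series $cP_{H'}$ has nonnegative
coefficients and constant term $1$. Using \eqref{phi}, we get
\begin{equation}\label{positive}
\nu\big(\Psi(A_X^{\,c})\big)
=\prod_{H\subseteq G}\Big(\Phi_{\cX_H}\big(t^{[G:H]}\big)\Big)^{cP_H}.
\end{equation}

Compare the coefficients of $t^n$. On the left hand side, $\tau_N$ gives zero by
\eqref{vanishing}. On the right hand side all exponents are nonnegative. So the
coefficient is a sum of terms $\nu(\cY)$, where each $\cY$ is a product of stacks
$\cS^i(\cX_H)$ and hence is smooth and proper. Every term has
$\tau_N\nu(\cY)\ge0$. The factor $\Phi_{X\st G}(t^{|G|})$, which belongs to the
trivial subgroup, contributes the term $\cY=\cS^m(X\st G)$. For this term
$\tau_N\nu(\cY)>0$ by Proposition \ref{growth}. This is a contradiction.
\end{proof}

As a first application, we show that rationality of the zeta function does not
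descend along finite extensions, already in dimension three.

\begin{prop}\label{threefold}
There is a smooth projective threefold over $K=\C(s)$ whose zeta function is not
rational over $\Kvar{K}[\LL^{-1}]$, and whose base change to $L=\C(\sqrt s)$ is a
rational variety with rational zeta function over $\Kvar{L}$.
\end{prop}

\begin{proof}
In Section 2 of \cite{ArtinMumford}, Artin and Mumford construct a smooth
projective threefold $Y$ with $2$-torsion in $H^3(Y,\Z)$. They prove that it is
unirational by exhibiting a quadratic extension of $\C(Y)$ which is purely
transcendental over $\C$. Let $X$ be a smooth projective model of this extension on
which the Galois involution is regular. Then $(*)$ holds for $G=\mu_2$, so Theorem
\ref{criterion} applies to $\widetilde X$.

On the other hand, $\widetilde X_L=X_L$. By weak factorization, $[X]$ is a
$\Z[\LL]$-linear combination of $1$ and of classes of smooth projective curves. We
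have $\zeta_{\LL x}(t)=\zeta_x(\LL t)$ by Lemma 4.4 of G\"ottsche,
\cite{Goettsche}. So $\zeta_X$ is rational by Kapranov's theorem, and so is its
base change to $L$.
\end{proof}

\begin{rem}
For $r=0$, Theorem \ref{criterion} gives a restriction of the kind that Shein
expects in \cite{Shein}. If the zeta function of a smooth projective complex
variety is rational after inverting $\LL$, then its third integral cohomology group
is torsion free.
\end{rem}

\section{Tori}
\label{sectiontori}
Finally we take $p=2$ and $G=(\mu_2)^3$, which we also view as the Galois group of
$k(\sqrt{s_1},\sqrt{s_2},\sqrt{s_3})$ over $k=\Q(s_1,s_2,s_3)$. If a $G$-variety is
defined over $\Q$, its twisted form is defined over $k$.

\begin{thm}\label{tori}
There is a torus $T$ over $k$ of dimension at most $17$, split by
$k(\sqrt{s_1},\sqrt{s_2},\sqrt{s_3})$, such that no finitely generated subring of
$\Kvar{k}[\LL^{-1}]$ contains all the classes $[\Sym^nT]$. In particular,
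$\zeta_T$ is rational neither over $\Kvar{k}$ nor over $\Kvar{k}[\LL^{-1}]$. There
is also a form over $k$ of a smooth projective toric variety, with a rational
point, which has these properties.
\end{thm}

\begin{proof}
We use an example of Saltman from \cite{Saltman1} (compare Example 8.12 in
\cite{CTS}). Let $g_1,g_2,g_3$ generate $G$, and define a lattice $M$ by the exact
sequence
$$0\longrightarrow M\longrightarrow\Z[G]^3\longrightarrow\Z[G]\longrightarrow\Z
\longrightarrow0,$$
in which the $i$-th basis vector is sent to $g_i-1$. Then $M$ is faithful of rank
$17$. Let $\C(M)$ be the function field of the torus with character lattice $M$. By
Theorem 12 of Saltman, \cite{Saltman2}, the unramified Brauer group of $\C(M)^G$ is
$$\ker\Big(H^2(G,\Q/\Z\oplus M)\longrightarrow\prod_BH^2(B,\Q/\Z\oplus M)\Big),$$
where $B$ runs through the subgroups of $G$ generated by at most two elements. By
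dimension shifting, $H^2(B,M)=\widehat H^0(B,\Z)=\Z/|B|$ for every subgroup $B$,
and the restriction maps are the reductions. So the class of $4$ in
$H^2(G,M)=\Z/8$ is an unramified class of order two. For a smooth projective model
$Y$ of $\C(M)^G$, which is unirational, we have $\Br(Y)=\Tors H^3(Y,\Z)$. Hence
$H^3(Y,\Z)$ contains an element of order two.

There is a $G$-invariant smooth projective fan for this torus (see
Colliot-Th\'el\`ene, Harari and Skorobogatov, \cite{CTHS}). Let $X$ be the
associated toric variety. It is defined over $\Q$, together with the action of $G$,
and it satisfies $(*)$. By Theorem \ref{criterion}, $A_X$ is not bounded. The
composite
\begin{equation}\label{composite}
\Kvar{k}[\LL^{-1}]\longrightarrow\Kvar{K}/(\LL-1)\overset{S}{\longrightarrow}R
\end{equation}
maps the zeta function of the twisted form of $X$ over $k$ to $A_X$. The neutral
element of the torus gives a rational point of this form. By Remark \ref{fg}, this
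proves the last assertion.

The group $G$ permutes the finitely many torus orbits $O\subseteq X$. Each $O$ is a
quotient of the open torus, and its stabilizer $G_O\subseteq G$ acts on it by group
automorphisms. Choose a retraction $G\to G_O$, and let $G$ act on $O$ through it.
The $G$-invariant cycles on the union of the translates of $O$ in $X$ correspond to
the $G_O$-invariant cycles on $O$, with degrees multiplied by $[G:G_O]$. Therefore
$$A_X(t)=\prod_OA_O\big(t^{[G:G_O]}\big),$$
where $O$ runs through representatives for the action of $G$ on the set of orbits.
As $A_X$ is not bounded, some $A_O$ is not bounded.

Let $T$ be the twisted form of this $O$ over $k$. It is a torus of dimension at
most $17$ with the required splitting field, and \eqref{composite} maps $\zeta_T$
to $A_O$. We conclude by Remark \ref{fg}.
\end{proof}

\begin{rem}
The proof applies to every faithful $G$-lattice $M$ for which $\C(M)^G$ has
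nontrivial unramified Brauer group. Hoshi, Kang and Yamasaki in \cite{HKY} find
such lattices of rank $7$, so one can achieve $\dim T\le7$. The proof also shows
that the zeta function of $T$ stays irrational over $\C(s_1,s_2,s_3)$ and over
$\C((s_1))((s_2))((s_3))$.
\end{rem}

\begin{rem}
The argument gives a finite list of tori containing a counterexample, but does not
tell which member of the list it is. It does not treat tori over number fields or
Severi--Brauer varieties. Nor does it decide whether the zeta functions above are
pointwise rational, which is a weaker property introduced in \cite{LL2}.
\end{rem}

\end{document}
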